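\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\nf}{nf}
\DeclareMathOperator{\port}{port}
\DeclareMathOperator{\diam}{diam}
\newcommand{\defn}{\medskip\noindent\textbf{Definition.} }

\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem \ref{main}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Rewriting systems for cubulated groups]{Marked crossings, and finite complete rewriting systems for cubulated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every group acting properly and cocompactly on a CAT(0) cube complex has a finite complete rewriting system. This covers all virtually compact special groups and all cocompact lattices in products of trees. The main step is a theorem about cocompact actions that need not be proper, which builds a rewriting system for the group from one for a finite index subgroup of a vertex stabilizer.

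Termination is proved by counting the crossings of a path with hyperplanes, and by following marked crossings through an arbitrary sequence of reductions. A simpler count shows that every finitely generated Coxeter group also has a finite complete rewriting system.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Three things are usually asked of a rewriting system for a group: that it be finite, terminating, and confluent. A system with all three properties is called finite and complete. It brings every word to a normal form by local substitutions, applied in any order whatever. This solves the word problem, and it also produces a classifying space with finitely many cells in each dimension \cite{Brown}. The existence of such a system depends on the generating set, and much of the difficulty of the subject lies in finding suitable generators.

Finite complete rewriting systems are known for surface groups and for many Coxeter groups, including those of large type \cite{Hermiller}, for right-angled Artin groups \cite{HM}, and for constructible soluble groups \cite{GS}. It is an open problem whether every automatic group has one \cite[Problem 2.8]{DDM}. A principal source of automatic groups is the class of \emph{cubulated} groups, by which we mean groups acting properly and cocompactly on CAT(0) cube complexes \cite{NR}, and the problem has remained open for this class. The closest result that we know is due to Gray and Linton \cite{GL}. They treat finitely generated virtually free-by-cyclic groups, and deduce the case of virtually compact special groups which are both hyperbolic and locally quasi-convex.

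At first sight cube complexes already supply what is needed. The normal cube paths of Niblo and Reeves \cite{NR} join any two vertices in a unique way, and they are recognized by a local condition. But they are normal forms for a groupoid, with one object for each orbit of vertices. To read a path as a word in finitely many group elements, one must cut it at vertices of a single orbit, and a normal path can avoid that orbit for arbitrarily long. For instance, in the free group on $a,b$, consider the subgroup of words with even exponent sum in $a$. The reduced path $ab^{n}a$ visits this subgroup only at its two ends. One can insert detours to the chosen orbit, but then a substitution may lengthen a path, and the usual proof of termination is lost.

The same difficulty lies behind a question of Groves and Smith \cite[Question 2]{GS}, who asked whether finite complete rewriting systems pass to subgroups of finite index. For a subgroup $H$ of index $n$, Pride and Wang \cite{PW} obtain a system for the free product of $H$ with a free group of rank $n-1$. An extra free factor appears in the main theorem of \cite{GL} as well. We show that for cubulated groups no such factor is needed.

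\begin{thm*}
Every group acting properly and cocompactly on a CAT(0) cube complex has a finite complete rewriting system.
\end{thm*}

The group may have torsion, and it need not be hyperbolic, virtually special, or residually finite. We also prove the corresponding statement for all finitely generated Coxeter groups, which removes the restrictions on the Coxeter diagram in \cite{Hermiller}.

The paper has three sections. The first fixes terminology, lists examples, and states the theorems. The second deduces the theorem above from a result about actions that need not be proper, and then treats Coxeter groups. The third proves that result. It begins with the geometry of greedy paths, goes on to construct the rewriting system, and ends with the proof of termination.

Our strategy is adapted from the proof of coherence for symmetric monoidal bicategories by Gurski and Osorno \cite[\S 3]{GO}. They divide the reductions of a positive braid word into those which rearrange crossings and those which cancel two crossings. The left-weighted factorization of \cite{EM} exposes the cancellations, and an arbitrary sequence of rearrangements is controlled by marking crossings and carrying the marks along. For us, hyperplanes play the part of pairs of strands, and normal cube paths play the part of left-weighted factorizations. The new ingredient is a finite convex set, the template, whose translates replace the vertices of a path. It is shaped so that detours to the chosen orbit create no crossings. Once the number of crossings has stopped decreasing, a marked crossing on each side of a detour keeps the neighbouring parts of the path from running into it.

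We use the structure theory of Caprace and Sageev \cite{CS} to find the template. Termination of greedy normalization in the absence of detours is the subject of \cite{DG, HO}. The idea of replacing a distant group element by a nearer one which looks the same from the base point was suggested by the atoms of \cite{BBM}. We do not settle the problem for all automatic groups, nor the question of Groves and Smith in general.

\section{Background}

This section contains the terminology for rewriting systems and cube complexes, some examples of cubulated groups, and the statements of our results. General references for cube complexes are \cite{Roller} and \cite[\S 2]{CS}.

\subsection{Definitions}

We use a formulation of completeness that is convenient when the group is given in advance.

\defn A \emph{rewriting system} for a group $G$ consists of an alphabet $\Sigma$, a surjective monoid homomorphism $\Sigma^{*}\to G$ assigning to each word its \emph{value}, and a set of rules $u\to u'$ in which $u$ and $u'$ have the same value. A \emph{reduction} replaces a subword $u$ by $u'$, and a word is \emph{irreducible} if no reduction applies to it. The system is \emph{finite} if it has finitely many letters and rules. It is \emph{complete} if there is no infinite sequence of reductions and distinct irreducible words have distinct values.

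\medskip
This is equivalent to asking that the system be terminating and confluent, and that it present $G$ as a monoid. Finite groups and $\Z$ have finite complete rewriting systems, given by the multiplication table and by free cancellation. We need two closure properties.

\begin{lem}[\cite{GS}]\label{closure}
A group $G$ has a finite complete rewriting system if some subgroup of finite index has one, or if there is a normal subgroup $P$ such that $P$ and $G/P$ each have one.
\end{lem}

We identify a CAT(0) cube complex $X$ with its set of vertices, and groups act by cubical automorphisms. Each hyperplane partitions $X$ into two \emph{halfspaces}, its sides. For a halfspace $h$ we write $h^{*}$ for its complement and $\hat h$ for its hyperplane. A hyperplane \emph{cuts} a set if both of its sides meet the set. Two hyperplanes \emph{cross} if each cuts both sides of the other. A \emph{convex} set is a nonempty intersection of halfspaces. The following standard facts will be used freely.
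\begin{itemize}
\item Two distinct vertices are separated by a finite, nonzero number of hyperplanes. A family of pairwise crossing hyperplanes has at most $\dim X$ members.
\item Disjoint convex sets are separated by a hyperplane. Finitely many pairwise intersecting convex sets have a common vertex (the Helly property).
\item For a convex set $Y$ and a vertex $v$, there is a unique vertex $y\in Y$ such that no hyperplane separating $y$ from $v$ cuts $Y$. It is called the \emph{gate} of $v$ in $Y$.
\end{itemize}

\defn For halfspaces $h\subsetneq h'$, write $h\ll h'$ if no hyperplane cuts both $h$ and $h'^{*}$.

\begin{rem}\label{strong}
The condition says that no hyperplane crosses both $\hat h$ and $\hat h'$, so that these are strongly separated in the sense of \cite{BC}. It persists when $h$ is made smaller or $h'$ larger. If $h\ll h'$ and a hyperplane $k$ cuts $h$, then one side of $k$ is contained in $h'$. Consequently every hyperplane which crosses $k$ cuts $h'$.
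\end{rem}

\defn An action of $G$ on $X$ is \emph{ample} if
\begin{enumerate}
\item[(A1)] for every halfspace $h$ there is $g\in G$ with $gh\subseteq h^{*}$,
\item[(A2)] there are halfspaces $h_{1}\ll h_{2}$, and
\item[(A3)] there are three pairwise disjoint halfspaces.
\end{enumerate}

\begin{lem}\label{translate}
Assume \textup{(A1)} and \textup{(A2)}. For any halfspaces $h,h'$ there is $g\in G$ with $gh\ll h'$.
\end{lem}
\begin{proof}
Write $h\preceq h'$ if some translate of $h$ is contained in $h'$. This relation is transitive, and $h\preceq h^{*}$ for every $h$. If $\hat h$ and $\hat h'$ do not cross, then a side of the first is contained in a side of the second, and so $h\preceq h'$. Every hyperplane fails to cross one of $\hat h_{1},\hat h_{2}$, and these do not cross each other. Hence $h\preceq h'$ for all $h,h'$. Now translate $h_{2}$ into $h'$, and translate $h$ into the corresponding copy of $h_{1}$.
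\end{proof}

\subsection{Examples}

The following families show the range of the main theorem.

\medskip\noindent\textbf{Example 1.} The fundamental group of any compact nonpositively curved cube complex is cubulated. This includes the compact special groups of \cite{HW}, and in particular all finite index subgroups of finitely generated right-angled Artin groups.

\medskip\noindent\textbf{Example 2.} Cocompact lattices in products of finitely many locally finite trees are cubulated. Among them are the simple groups of \cite{BM}.

\medskip\noindent\textbf{Example 3.} Groups with a finite $C'(1/4)$--$T(4)$ small cancellation presentation are cubulated \cite{Wise}.

\medskip
Not every Coxeter group is cubulated: the $(3,3,3)$ triangle group is an exception \cite{Hagen}. Coxeter groups therefore need their own argument.

\subsection{Statements of the theorems}

We prove three theorems. The first is the one announced in the introduction.

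\begin{thm}\label{main}
Every group acting properly and cocompactly on a CAT(0) cube complex has a finite complete rewriting system.
\end{thm}

A finite index subgroup of a cubulated group is cubulated, so Lemma \ref{closure} gives the next statement.

\begin{cor}
Every group commensurable with a cubulated group has a finite complete rewriting system. In particular, every virtually compact special group has one.
\end{cor}

A group acting properly on a product need not act properly on the factors. To argue by induction on dimension, we must therefore allow infinite stabilizers. The second theorem does this, and its proof occupies most of the paper.

\begin{thm}\label{stabilizers}
Let $G$ act amply on a locally finite CAT(0) cube complex $X$, with finitely many orbits of vertices. Suppose that every finite index subgroup of every vertex stabilizer has a finite complete rewriting system. Then $G$ has a finite complete rewriting system.
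\end{thm}

The third theorem is independent of the other two.

\begin{thm}\label{coxeter}
Every finitely generated Coxeter group has a finite complete rewriting system.
\end{thm}

\section{Cubulated groups and Coxeter groups}

In \S\ref{cubulated} we assume Theorem \ref{stabilizers} and deduce Theorem \ref{main}. In \S\ref{coxsec} we prove Theorem \ref{coxeter}. A Coxeter group acts transitively on its chambers, so that proof shows what the method looks like when no detours are needed.

\subsection{Cubulated groups}\label{cubulated}

A CAT(0) cube complex is \emph{essential} if every halfspace contains vertices arbitrarily far from its complement. It is \emph{irreducible} if it is not a nontrivial product. We use the following results of Caprace and Sageev.

\begin{thm}[\cite{CS}]\label{cs}
Let an infinite group $K$ act properly and cocompactly on a CAT(0) cube complex $X$.
\begin{enumerate}
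\item[(a)] \textup{(Proposition 3.5.)} The group $K$ acts properly and cocompactly on an essential CAT(0) cube complex of dimension at most $\dim X$.
\item[(b)] \textup{(Proposition 2.6.)} The complex $X$ is a finite product of irreducible complexes, and a finite index subgroup of $K$ acts factor by factor.
\item[(c)] \textup{(Corollary 4.9.)} If $X$ is essential and irreducible, then either all hyperplanes are compact or $K$ fixes no point of the visual boundary.
\item[(d)] \textup{(Flipping Lemma and Irreducibility Criterion, \S 1.2.)} If $X$ is essential and irreducible and $K$ fixes no point of the visual boundary, then \textup{(A1)} and \textup{(A2)} hold.
\end{enumerate}
\end{thm}

\begin{lem}\label{dichotomy}
Let an infinite group $K$ act properly and cocompactly on an essential, irreducible CAT(0) cube complex $X$. Then either $X$ has exactly two ends or the action is ample.
\end{lem}
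\begin{proof}
Assume that $X$ does not have exactly two ends. If its hyperplanes are compact, then $X$ has more than two ends, since it is essential. A finitely generated group with more than two ends fixes none of them; this is a standard consequence of Stallings' theorem \cite{Stallings}. So in both cases of Theorem \ref{cs}(c), $K$ fixes no point of the visual boundary, and (A1) and (A2) hold.

By Lemma \ref{translate} there are a halfspace $h$ and an element $f\in K$ with $fh\ll h$. The translates of $E=h\setminus fh$ by the powers of $f$ partition $X$. If $E$ were finite, $X$ would have two ends. So $E$ is infinite and is cut by infinitely many hyperplanes. None of these cuts $f^{2}h$ or $f^{-1}h^{*}$, and only finitely many separate those two halfspaces. One of them therefore has both halfspaces on the same side. Its other side, together with $f^{2}h$ and $f^{-1}h^{*}$, gives (A3).
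\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We induct on the dimension of the complex. Finite groups cause no difficulty, and this covers dimension zero. Let $G$ be infinite. By Theorem \ref{cs}(a),(b) and Lemma \ref{closure}, we may assume that $G$ acts factor by factor on $X_{1}\times X_{2}$, where $X_{1}$ is unbounded, essential and irreducible. The complex $X_{2}$, which may be a point, has smaller dimension than the original one. Both factors are locally finite. The stabilizer of a vertex of either factor acts properly and cocompactly on the other factor, and so Lemma \ref{dichotomy} applies to $X_{1}$ and a subgroup of $G$.

If that subgroup acts amply on $X_{1}$, then so does $G$. Every finite index subgroup of the stabilizer of a vertex of $X_{1}$ acts properly and cocompactly on $X_{2}$, so it has a finite complete rewriting system by induction. Theorem \ref{stabilizers} finishes this case.

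Otherwise $X_{1}$ has two ends, and by Lemma \ref{closure} we may assume that $G$ fixes both. Choose a finite connected subgraph $C$ of the 1-skeleton of $X_{1}$ whose complement consists of two infinite components $E$ and $E'$. For $g\in G$ the sets $gE$ and $E$ differ by finitely many vertices, and
\[
\tau(g)=|gE\setminus E|-|E\setminus gE|
\]
defines a homomorphism $G\to\Z$. If $gC$ lies in $E$ then $gE\subsetneq E$, and if $gC$ lies in $E'$ then $E\subsetneq gE$. Hence $\tau$ is nonzero, and its kernel $P$ has finite orbits in $X_{1}$. On a vertex stabilizer $\tau$ takes finitely many values, so it vanishes there. It follows that $P$ acts properly and cocompactly on $X_{2}$. Since $G/P\cong\Z$, induction and Lemma \ref{closure} complete the proof.
\end{proof}

\subsection{Coxeter groups}\label{coxsec}

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\ell$ be its length function. A product $uv$ is \emph{reduced} if $\ell(uv)=\ell(u)+\ell(v)$, and then $u$ is a \emph{prefix} and $v$ a \emph{suffix} of $uv$. Dyer and Hohlweg \cite[Corollary 1.2]{DH} proved that there is a finite \emph{Garside shadow}. This is a set $\cB\subseteq W$ which contains $S$ and is closed under suffixes and under joins in the prefix order. Each $w\in W$ then has a greatest prefix $\pi(w)$ in $\cB$. By \cite[\S 2.2]{HNW}, the elements $w$ and $\pi(w)$ have the same prefixes in $S$, and
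\begin{equation}\label{head}
\pi(uv)=\pi(u\pi(v))\quad\text{whenever $uv$ is reduced.}
\end{equation}

\begin{lem}\label{expose}
If $u\pi(v)$ is reduced, then so is $uv$.
\end{lem}
\begin{proof}
We induct on $\ell(u)$. Write $u=su'$ as a reduced product with $s\in S$. By induction $u'v$ is reduced, so \eqref{head} shows that $u'v$ and $u'\pi(v)$ have the same prefixes in $S$. As $s$ is not a prefix of the second, it is not a prefix of the first.
\end{proof}

Rules of the second kind below are those used for Artin monoids in \cite{DG}. Lemma \ref{expose} says that they expose every cancellation.

\begin{proof}[Proof of Theorem \ref{coxeter}]
Take the alphabet $\cB\setminus\{1\}$, and separate letters by bars. There are two kinds of rule with left side $a|b$.
\begin{itemize}
\item If $ab$ is not reduced, replace $a|b$ by a chosen reduced word in $S$ for $ab$.
\item If $ab$ is reduced and $\pi(ab)\neq a$, write $ab=\pi(ab)b'$. Since $a$ is a prefix of $\pi(ab)$, the element $b'$ is a suffix of $b$ and lies in $\cB$. Replace $a|b$ by $\pi(ab)|b'$, omitting $b'$ if it is trivial.
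\end{itemize}
For a word $a_{1}|\cdots|a_{n}$, rules of the first kind decrease $\sum\ell(a_{i})$. Rules of the second kind preserve this sum and increase $(\ell(a_{1}),\ldots,\ell(a_{n}))$ lexicographically. There are finitely many sequences of positive integers with a given sum, so the system terminates.

Suppose that $a_{1}|\cdots|a_{n}$ is irreducible. By descending induction on $i$, Lemma \ref{expose} and \eqref{head} show that $a_{i}\cdots a_{n}$ is reduced and that $\pi(a_{i}\cdots a_{n})=a_{i}$. The letters are therefore determined, one after another, by the value of the word.
\end{proof}

\section{Proof of the theorem on ample actions}

From now on $G$ and $X$ are as in Theorem \ref{stabilizers}. In particular, $X$ is finite-dimensional. We first describe normal cube paths in terms of gates, and then construct the template. This leads to a finite rewriting system with unique normal forms. The last two parts prove that it terminates.

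\subsection{Greedy paths}

We need normal cube paths that start at a convex set, so we develop their properties from the beginning. Parameters $s,t$ are nonnegative integers.

\defn Let $Y$ be convex. For a hyperplane $k$ which does not cut $Y$, let $k^{+}$ be the side disjoint from $Y$. Order these hyperplanes by $k\leq k'$ if $k'^{+}\subseteq k^{+}$. The \emph{height} of $k$ over $Y$ is the largest cardinality of a chain with top element $k$. For a second convex set $Z$, let $\cW(Y,Z)$ be the set of hyperplanes separating $Y$ from $Z$, and let $\cW_{>t}(Y,Z)$ consist of those of height greater than $t$. Let $d(Y,Z)$ be the greatest height in $\cW(Y,Z)$, or $0$ if this set is empty.

\medskip
The set $\cW(Y,Z)$ is finite and downward closed, so heights can be computed inside it. Its order is determined by the sides containing $Z$. Passing to the ordered subset $\cW_{>t}(Y,Z)$ lowers all remaining heights by $t$. The height of $k$ over $Y$ equals $d(Y,k^{+})$.

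The number $d(Y,Z)$ is the largest size of a family of pairwise non-crossing hyperplanes separating $Y$ from $Z$. It is therefore symmetric, it can only increase when $Y$ or $Z$ is made smaller, and $d(Y,Z)\leq d(Y,c)+d(c,Z)$ for every vertex $c$. On vertices $d$ is a metric. Its balls are finite, because distinct members of $\cW(y,z)$ of equal height cross. Put $Y^{+t}=\{z: d(Y,z)\leq t\}$.

\begin{lem}\label{thicken}
The set $Y^{+t}$ is convex, and $\cW(Y^{+t},Z)=\cW_{>t}(Y,Z)$ for every convex $Z$. In particular, $d(Y,Z)\leq t$ if and only if $Y^{+t}$ meets $Z$.
\end{lem}
\begin{proof}
The set $Y^{+t}$ is the intersection of the halfspaces $(k^{+})^{*}$ over all $k$ of height greater than $t$. So it is convex, and no such $k$ cuts it. Now let $k$ have height at most $t$, and let $z$ be the gate in $k^{+}$ of a vertex of $Y$. No $k'\in\cW(Y,z)$ cuts $k^{+}$, so each satisfies $k'\leq k$. Thus $z\in Y^{+t}$, and $k$ cuts $Y^{+t}$.
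\end{proof}

\defn For a convex set $Y$ and a vertex $v$, let $\gamma_{t}(Y,v)$ be the gate of $v$ in $Y^{+t}$. These vertices form the \emph{greedy path} from $Y$ to $v$.

\medskip
By Lemma \ref{thicken}, the vertex $\gamma_{t}(Y,v)$ is characterized by the equation
\begin{equation}\label{greedyeq}
\cW(\gamma_{t}(Y,v),v)=\cW_{>t}(Y,v).
\end{equation}
Thus the path crosses each hyperplane as early as possible. When $Y$ is a vertex, it is the normal cube path of \cite{NR}.

\begin{lem}\label{greedy}
Write $\gamma_{t}=\gamma_{t}(Y,v)$, and let $Z$ be convex.
\begin{enumerate}
\item[(a)] $d(Y,\gamma_{t})=\min\{t,d(Y,v)\}$.
\item[(b)] $\gamma_{s}(\gamma_{t},v)=\gamma_{s}(Y^{+t},v)=\gamma_{s+t}$. If $s\leq t$, then $\gamma_{s}(Y,\gamma_{t})=\gamma_{s}$.
\item[(c)] If $v\in Z$, then $\cW(\gamma_{t},Z)=\cW_{>t}(Y,Z)$.
\item[(d)] $d(\gamma_{t},Z)\leq\max\{d(v,Z),\,d(Y,Z)-t\}$.
\item[(e)] If $c=\gamma_{t}(Y,w)$ and $w=\gamma_{s}(c,v)$ with $s\geq1$, then $c=\gamma_{t}$.
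\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{greedyeq}, $\cW(Y,\gamma_{t})$ consists of the members of $\cW(Y,v)$ of height at most $t$, which gives (a). The first three vertices in (b) are separated from $v$ by the same hyperplanes. For $s\leq t$, a hyperplane separating $\gamma_{s}$ from $\gamma_{t}$ has height greater than $s$, so it does not cut $Y^{+s}$. This gives the rest of (b). For (c), discard from both sides of \eqref{greedyeq} the hyperplanes which cut $Z$.

For (d), suppose that $n=d(\gamma_{t},Z)>d(v,Z)$, and choose a chain $k_{1}<\cdots<k_{n}$ in $\cW(\gamma_{t},Z)$. Then $k_{1}$ separates $\gamma_{t}$ from $v$, since otherwise the whole chain would separate $v$ from $Z$. So $k_{1}\in\cW_{>t}(Y,v)$, and the chain extends downward to a chain of size $n+t$ in $\cW(Y,Z)$.

For (e), note that $c\in Y^{+t}$. If some $k\in\cW(c,v)$ cut $Y^{+t}$, then so would a minimal element $k'\leq k$ of $\cW(c,v)$. But $k'$ separates $c$ from $w$, and $c$ is the gate of $w$ in $Y^{+t}$. So there is no such $k$, and $c$ is the gate of $v$.
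\end{proof}

\subsection{The template}

The template has finitely many arms, pointing in well separated directions. We arrange that any vertex of a path, together with one vertex behind it and one ahead of it, fits into a translate of some arm.

\begin{lem}\label{arms}
There are a finite set $J$ with at least two elements and, for each $j\in J$, a vertex and halfspaces
\[
c_{j}\in A_{j}^{0}\ll A_{j}^{1}\ll A_{j}^{2}\ll A_{j}^{3}\ll A_{j}^{4},
\]
with the following properties. The $A_{j}^{4}$ are pairwise disjoint. For any vertices $u,y,w$ there are $g\in G$ and $j\in J$ with $gc_{j}=y$ and $u,w\in gA_{j}^{0}$.
\end{lem}
\begin{proof}
By (A3), some halfspace contains two disjoint halfspaces. By Lemma \ref{translate} every halfspace does, so there are arbitrarily large families of pairwise disjoint halfspaces. For each $y$ in a set of orbit representatives of vertices, choose three pairwise disjoint halfspaces not containing $y$. Let $J$ be the set of pairs $j=(y,U)$, where $U$ is the complement of one of these three. Given $y$, any two vertices lie together in one of the three sets $U$.

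Choose pairwise disjoint halfspaces $A_{j}^{4}$. Using Lemma \ref{translate}, choose $A_{j}^{3},A_{j}^{2},A_{j}^{1}$ in turn, and then $g_{j}$ with $g_{j}U\ll A_{j}^{1}$. Put $c_{j}=g_{j}y$ and $A_{j}^{0}=g_{j}U$.
\end{proof}

Fix these data and a linear order on $J$. Note that no hyperplane cuts two different sets $A_{j}^{3}$. Choose an integer $r$ with
\[
r\geq d(c_{i},c_{j})\quad\text{and}\quad r\geq d\big(c_{j},(A_{j}^{0})^{*}\big)\qquad\text{for all } i,j\in J,
\]
and put $B_{j}=c_{j}^{+r}$.

\defn The \emph{template} $N$ is the convex hull of $\bigcup_{j}(B_{j}\cap A_{j}^{2})$. It is a finite set.

\defn Let $Y$ be a convex set disjoint from $N$, and let $\Lambda(Y)$ consist of the members of $\cW(Y,N)$ of greatest height over $Y$. Let $j$ be the least index such that some member of $\Lambda(Y)$ cuts $A_{j}^{3}$. If there is no such index, let $j$ be the least element of $J$. We put $\port(Y)=c_{j}$.

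\medskip
A path from $Y$ to the template will be aimed at $\port(Y)$. It matters that this vertex depends only on $\Lambda(Y)$, the last layer of hyperplanes between $Y$ and $N$.

\begin{lem}\label{template}
Let $Y$ be convex and let $j\in J$.
\begin{enumerate}
\item[(a)] A hyperplane which cuts $A_{j}^{2}$ cuts $N$ if and only if it cuts $B_{j}$.
\item[(b)] If $Y$ meets $A_{j}^{2}$, then $\cW(N,Y)=\cW_{>r}(c_{j},Y)$. If $v\in A_{j}^{2}$, then $\gamma_{t}(N,v)=\gamma_{t+r}(c_{j},v)$.
\item[(c)] If $Y$ is disjoint from $N$ and meets $A_{j}^{m}$, where $m\leq3$, then $Y\subseteq A_{j}^{m+1}$ and $\port(Y)=c_{j}$.
\item[(d)] If $Y$ is disjoint from $N$, there is $\lambda\in\Lambda(Y)$ such that every hyperplane which crosses $\lambda$ and cuts $N$ also cuts $\port(Y)^{+r}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $k$ cut $N$. If $k$ separates two of the vertices $c_{i}$, then it cuts every ball $B_{i}$, because each ball contains all of those vertices. If not, then some vertex of some $B_{i}\cap A_{i}^{2}$ is separated by $k$ from $c_{i}$. Thus
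\begin{equation}\label{either}
\text{$k$ cuts every $B_{i}$, or $k$ cuts $B_{i}\cap A_{i}^{2}$ for some $i$.}
\end{equation}

For (a), let $k$ cut $A_{j}^{2}$. If $k$ cuts $N$, the second alternative in \eqref{either} forces $i=j$, so in either case $k$ cuts $B_{j}$. Conversely, if $k$ cuts $B_{j}$, then each side of $k$ meets $B_{j}\cap A_{j}^{2}$ by the Helly property.

For (b), every member of $\cW(c_{j},Y)$ cuts $A_{j}^{2}$. So (a) gives $\cW(N,Y)=\cW(B_{j},Y)$, and we apply Lemma \ref{thicken}. The second assertion follows from \eqref{greedyeq}.

For (c), every $k\in\cW(Y,N)$ cuts $A_{j}^{m}$. It therefore cuts $A_{j}^{3}$ and no other $A_{i}^{3}$, which identifies the port. By Remark \ref{strong}, one side of $k$ is contained in $A_{j}^{m+1}$. The side containing $N$ contains $c_{i}$ for $i\neq j$, so it must be the side containing $Y$.

For (d), let $\port(Y)=c_{l}$. Choose $\lambda\in\Lambda(Y)$ cutting $A_{l}^{3}$ if possible, and arbitrarily otherwise. In both cases $\lambda$ cuts no $A_{i}^{3}$ with $i\neq l$. By Remark \ref{strong}, a hyperplane crossing $\lambda$ cuts no $A_{i}^{2}$ with $i\neq l$. If it cuts $N$, then it cuts $B_{l}$ by \eqref{either}.
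\end{proof}

\subsection{The rewriting system}

We now place translates of the template along greedy paths, and read off letters and rules.

Let $H\leq G$ be the subgroup which fixes every $c_{j}$ and preserves every $A_{j}^{m}$. By local finiteness it has finite index in a vertex stabilizer, so it has a finite complete rewriting system. For a coset $x=gH$, the vertex $xc_{j}=gc_{j}$, the halfspaces $xA_{j}^{m}=gA_{j}^{m}$ and the set $N_{x}=gN$ are well defined. We call $N_{x}$ the template of $x$, and we apply Lemma \ref{template} to it by translation.

For cosets $p$ and $q=gH$, put
\[
D(p,q)=d(N_{p},N_{q}),\qquad v(p,q)=g\cdot\port(g^{-1}N_{p})\in N_{q}.
\]
The vertex $v(p,q)$ is defined when $D(p,q)\geq1$, and it is independent of the choice of $g$. It depends only on $q$ and on the members of $\cW(N_{p},N_{q})$ of greatest height.

\begin{lem}\label{tail}
Suppose that $N_{q}$ meets $xA_{j}^{2}$ and that $\cW(xc_{j},N_{q})=\cW_{>t}(N_{p},N_{q})$. Then $D(x,q)=\max\{0,D(p,q)-t-r\}$. If this number is positive, then $v(x,q)=v(p,q)$.
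\end{lem}
\begin{proof}
Lemma \ref{template}(b) gives $\cW(N_{x},N_{q})=\cW_{>r}(xc_{j},N_{q})=\cW_{>t+r}(N_{p},N_{q})$.
\end{proof}

Fix an integer $L>\diam N$, where the diameter is measured with $d$, and put $M=L+r$.

\defn Suppose that $D(p,q)>M$, and write $\gamma_{t}=\gamma_{t}(N_{p},v(p,q))$. The \emph{signature} of $(p,q)$ is the triple $\sigma(p,q)=(\gamma_{0},\gamma_{L},\gamma_{M})$. A \emph{successor} of $(p,q)$ is a coset $x$, together with an index $j$, such that
\[
xc_{j}=\gamma_{L}\qquad\text{and}\qquad\gamma_{0},\gamma_{M}\in xA_{j}^{0}.
\]
We then write $c(x)=xc_{j}$ and $A^{m}(x)=xA_{j}^{m}$. Whenever we speak of a successor of $(p,q)$, it is understood that $D(p,q)>M$.

\medskip
Successors exist by Lemma \ref{arms}. Part (c) of the next lemma is the purpose of the template: it will show that inserting a successor creates no crossings.

\begin{lem}\label{successor}
Let $x$ be a successor of $(p,q)$.
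\begin{enumerate}
\item[(a)] The halfspace $A^{0}(x)$ meets $N_{p}$ and contains $v(p,q)$. Moreover, $1\leq D(p,x)\leq L$ and $v(p,x)=c(x)$.
\item[(b)] $D(x,q)=D(p,q)-M\geq1$ and $v(x,q)=v(p,q)$.
\item[(c)] Every convex set which meets $N_{p}$ and $N_{q}$ also meets $N_{x}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $c=c(x)$ and $v=v(p,q)$. The vertex $\gamma_{0}$ lies in $N_{p}\cap A^{0}(x)$. The hyperplane bounding $A^{0}(x)$ has height at most $r$ over $c$. If it separated $c$ from $v$, it would separate $c$ from $\gamma_{r}(c,v)=\gamma_{M}$. So $v\in A^{0}(x)$. Since $d(N_{p},c)=L$, Lemma \ref{thicken} and the triangle inequality give $L-\diam N\leq D(p,x)\leq L$. Lemma \ref{template}(c) now gives $v(p,x)=c$, and (a) is proved. Part (b) follows from Lemmas \ref{greedy}(c) and \ref{tail}.

Disjoint convex sets are separated by a hyperplane, so it is enough to prove (c) for a halfspace $h$ meeting $N_{p}$ and $N_{q}$. We may assume that $c\in h^{*}$. Then $v\in h^{*}$ too. Indeed, otherwise $\hat h\in\cW(c,v)\subseteq\cW(N_{p},v)$, and $N_{p}$ would miss $h$. In particular, $\hat h$ cuts $N_{q}$.

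Let $\lambda\in\cW(N_{p},N_{q})$ be given by Lemma \ref{template}(d) for the template $N_{q}$. Its height exceeds $L$, so it separates $c$ from $v$, and hence cuts $h^{*}$. It cuts $h$ because $h$ meets $N_{p}$ and $N_{q}$. Thus $\hat h$ crosses $\lambda$, and the choice of $\lambda$ gives $d(v,h)\leq r$. By Lemma \ref{greedy}(d) we have $d(c,h)\leq r$, so $\hat h$ cuts $c^{+r}$. Finally, $\lambda$ cuts $A^{0}(x)$, so $\hat h$ cuts $A^{1}(x)$ by Remark \ref{strong}. Lemma \ref{template}(a) shows that $\hat h$ cuts $N_{x}$.
\end{proof}

The next lemma says that, as seen from $p$, the second coset along a path looks the same as its end.

\begin{lem}\label{local}
If $x$ is a successor of $(p,y)$ and $y$ is a successor of $(x,q)$, then $D(p,q)>M$ and $\sigma(p,q)=\sigma(p,y)$.
\end{lem}
\begin{proof}
Lemma \ref{successor} gives $v(p,y)=v(x,y)=c(y)$. Hence $c(y)\in A^{0}(x)$ and $c(x)=\gamma_{L}(N_{p},c(y))$. Put $v=v(x,q)$, so that $c(y)=\gamma_{L}(N_{x},v)$.

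Choose $k\in\cW(N_{x},N_{q})$ of height one. The side of $k$ containing $N_{q}$ contains $c(y)$, so it meets $A^{0}(x)$. It is disjoint from $N_{x}$, and so it lies in $A^{1}(x)$ by Lemma \ref{template}(c). Thus $N_{q}\subseteq A^{1}(x)$, and Lemma \ref{template}(b) gives $c(y)=\gamma_{M}(c(x),v)$. Parts (e) and (b) of Lemma \ref{greedy} now give
\[
c(x)=\gamma_{L}(N_{p},v),\qquad c(y)=\gamma_{L+M}(N_{p},v).
\]
By the first equation and Lemmas \ref{greedy}(c) and \ref{tail}, we have $D(p,q)=D(x,q)+M$ and $v(p,q)=v$. By the second equation and Lemma \ref{greedy}(b), the greedy paths from $N_{p}$ to $c(y)$ and to $v$ agree for $t\leq L+M$. So the signatures agree.
\end{proof}

For each triple of vertices $(u,y,w)$, choose a coset $\varphi(u,y,w)=gH$ and an index $j$ as in Lemma \ref{arms}. For $g\in G$ and a coset $q$ with $D(gH,q)>M$, put
\[
F(g,q)=g\cdot\varphi\big(g^{-1}\sigma(gH,q)\big).
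\]
With the chosen index, this is a successor of $(gH,q)$. It depends on $q$ only through the signature, and $F(g'g,g'q)=g'F(g,q)$.

Fix a finite complete rewriting system for $H$ on an alphabet $\Sigma$. Let $S\subseteq G$ be a set of representatives of the cosets $sH\neq H$ with $D(H,sH)\leq M$. This set is finite, because balls in $X$ are finite and $H$ has finite index in a vertex stabilizer. Our alphabet is $\Sigma\sqcup S$.

\defn The \emph{normal form} $\nf(g)$ is defined recursively. For $g\in H$ it is the irreducible word in $\Sigma$ with value $g$. For $g\notin H$ it is $s\,\nf(s^{-1}g)$, where $s\in S$ represents $gH$ if $D(H,gH)\leq M$, and represents $F(1,gH)$ otherwise.

\medskip
The letter $s$ exists by Lemma \ref{successor}(a), and the recursion stops by Lemma \ref{successor}(b). In particular, the alphabet generates $G$ as a monoid.

\defn A pair of letters $s,s'\in S$ is \emph{normal} if $D(H,ss'H)>M$ and $F(1,ss'H)=sH$. The system $\mathcal{R}$ has the following rules:
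\begin{enumerate}
\item[(R1)] the rules of the system for $H$,
\item[(R2)] $\xi s\to\nf(\xi s)$ for $\xi\in\Sigma$ and $s\in S$,
\item[(R3)] $ss'\to\nf(ss')$ for each pair $s,s'\in S$ which is not normal.
\end{enumerate}

There are finitely many rules. Since $D(H,\xi sH)=D(H,sH)$, the right side of (R2) is one letter of $S$ followed by a word in $\Sigma$.

\begin{prop}\label{unique}
An irreducible word with value $g$ is equal to $\nf(g)$.
\end{prop}
\begin{proof}
An irreducible word has the form $s_{1}\cdots s_{n}w$, where each pair $s_{i},s_{i+1}$ is normal and $w$ is an irreducible word in $\Sigma$. The cases $n\leq1$ are immediate. Put $x_{i}=s_{1}\cdots s_{i}H$, so that $x_{n}=gH$. We claim that $D(H,x_{n})>M$ and $F(1,x_{n})=x_{1}$ whenever $n\geq2$.

For $n=2$ this is the definition of a normal pair. For $n>2$, induction and equivariance show that $x_{2}=F(s_{1},x_{n})$ is a successor of $(x_{1},x_{n})$. Also $x_{1}=F(1,x_{2})$ is a successor of $(H,x_{2})$. Lemma \ref{local} gives $D(H,x_{n})>M$ and $F(1,x_{n})=F(1,x_{2})=x_{1}$, as claimed. So $s_{1}$ is the first letter of $\nf(g)$, and induction on $n$ finishes the proof.
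\end{proof}

\subsection{Marked itineraries}

It remains to prove termination. In this part we dispose of the first two kinds of rule, translate the third into moves on lists of cosets, and follow marked crossings through those moves.

Write a word as $w_{0}s_{1}w_{1}\cdots s_{n}w_{n}$, with $s_{i}\in S$ and $w_{i}\in\Sigma^{*}$.

\begin{lem}\label{prefix}
Fix $m$. In a sequence of reductions in which \textup{(R3)} never changes the prefix $w_{0}s_{1}\cdots s_{m}w_{m}$, that prefix changes only finitely often. In particular, every infinite sequence of reductions uses \textup{(R3)} infinitely often.
\end{lem}
\begin{proof}
Say that a word in $\Sigma$ decreases when it is reduced by (R1) or loses its last letter. No word can decrease infinitely often. Indeed, restoring the lost letters would give an infinite sequence of reductions in the system for $H$.

Rule (R1) decreases one $w_{i}$. Rule (R2) decreases some $w_{i}$, and otherwise changes only $s_{i+1}$ and $w_{i+1}$. So each change of the prefix decreases $(w_{0},\ldots,w_{m})$ lexicographically. For the last assertion, take $m=n$ after the last use of (R3).
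\end{proof}

Assume for the rest of the paper, with a view to a contradiction, that we are given an infinite sequence of reductions.

\defn The \emph{itinerary} of a word is the list of cosets $x_{0},\ldots,x_{n}$, where $x_{0}=H$ and $x_{i}=w_{0}s_{1}\cdots w_{i-1}s_{i}H$.

\medskip
Rules (R1) and (R2) leave the itinerary unchanged. Suppose that (R3) is applied to $s_{i}s_{i+1}$; we say that it is applied \emph{at} the entry $x_{i}$. Put $p=x_{i-1}$ and $q=x_{i+1}$, and let $g$ be the value of the part of the word before $s_{i}$. The effect is the following sequence of moves.
\begin{itemize}
\item The entry $x_{i}$ is deleted.
\item If $D(p,q)>M$, the successor $F(g,q)$ is inserted between $p$ and $q$. As long as the left neighbour $p'$ of $q$ has $D(p',q)>M$, a further successor of $(p',q)$ is inserted between them.
\item If $p$ and $q$ are the same coset, one of these two entries is deleted as well. We delete $q$ unless it is the last entry, in which case we delete $p$. We call this a \emph{collapse}.
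\end{itemize}
A collapse cannot involve both the first and the last entry, since no letter of $S$ would remain. So we obtain an infinite sequence of moves, each of which deletes an interior entry or inserts a successor of two adjacent entries between them. An entry keeps its identity until it is deleted, and different entries may be the same coset. An entry is \emph{permanent} if it is never deleted. The first and last entries are permanent.

\defn Let $k$ be a hyperplane. Omit from the itinerary the entries whose templates are cut by $k$. A \emph{crossing} of $k$ is a pair of consecutive remaining entries whose templates lie on opposite sides of $k$.

\begin{lem}\label{count}
An itinerary has finitely many crossings in total. No move increases the number of crossings of any hyperplane.
\end{lem}
\begin{proof}
A hyperplane with a crossing cuts the union of the templates, which is a finite set. A deletion cannot increase the number of changes of side. Suppose that $x$ is inserted between $p$ and $q$, and that $N_{x}$ lies in a halfspace $h$. By Lemma \ref{successor}(c), $h^{*}$ misses $N_{p}$ or $N_{q}$. So the new entry is adjacent to an entry on the same side of $\hat h$, and the number of crossings is unchanged.
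\end{proof}

After discarding finitely many reductions, we may assume that no move changes the number of crossings of any hyperplane. Call an entry \emph{marked} if it is inserted after this point. A marked entry $x$ retains the vertex $c(x)$ and the halfspaces $A^{m}(x)$ which it had as a successor. The name comes from the next proof, where we mark one crossing on each side of $x$ and follow it.

\begin{lem}\label{marked}
As long as a marked entry $x$ is present, the templates of both of its neighbours meet $A^{1}(x)$.
\end{lem}
\begin{proof}
We treat each side of $x$ separately. Let $y$ be the neighbour on the given side when $x$ is inserted. By Lemma \ref{successor}(a),(b), $N_{y}$ meets $A^{0}(x)$ and is disjoint from $N_{x}$. Choose $k\in\cW(N_{x},N_{y})$ of height one, and let $h$ be its side containing $N_{y}$. By Lemma \ref{template}(c) we have $h\subseteq A^{1}(x)$, and the inclusion is proper since $c(x)\notin h$. The hyperplane bounding $A^{1}(x)$ therefore has height at least two over $h$. So the convex set $Z=h^{+1}$ is contained in $A^{1}(x)$. It meets $N_{x}$ because $d(N_{x},h)=1$.

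We show that the following statement remains true while $x$ is present: on the given side of $x$ there is an entry $z$ with $N_{z}\subseteq h$, such that the templates of all entries from $z$ to $x$ meet $Z$. This implies the lemma, and initially it holds with $z=y$.

Take $z$ as close to $x$ as possible. Insertions preserve the statement by Lemma \ref{successor}(c), and so do deletions of entries other than $z$. Suppose that $z$ is deleted. Going from $z$ towards $x$, the next template not cut by $k$ lies in $h^{*}$. Since the deletion does not lower the number of crossings of $k$, there must be an entry beyond $z$ whose template is not cut by $k$, and the first such entry $z'$ must have $N_{z'}\subseteq h$. The templates between $z'$ and $z$ are cut by $k$, so they meet $h\subseteq Z$. The statement now holds with $z'$.
\end{proof}

It follows that the detours at marked entries have no effect on where new entries are placed.

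\begin{cor}\label{exact}
Suppose that $x$ is inserted between $p$ and $q$. If $q$ is marked, then $v(p,q)=c(q)$. If $p$ is marked, then $c(x)=\gamma_{M}(c(p),v(p,q))$.
\end{cor}
\begin{proof}
The first assertion follows from Lemmas \ref{marked} and \ref{template}(c). If $p$ is marked, the same lemmas give $N_{q}\subseteq A^{2}(p)$, and we apply Lemma \ref{template}(b) to $c(x)=\gamma_{L}(N_{p},v(p,q))$.
\end{proof}

There are finitely many unmarked entries. Discarding further reductions, we may assume that all those still present are permanent.

\defn A \emph{segment} is a pair $(a,b)$ of permanent entries, with $a$ before $b$, such that all entries strictly between them are marked. We call these its \emph{inner} entries.

\begin{lem}\label{clock}
Let $(a,b)$ be a segment. From any moment at which $a$ and $b$ are present, one can assign an integer $t(x)$ to $a$, to $b$, and to each present or future inner entry $x$, with the following properties.
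\begin{enumerate}
\item[(a)] $t(a)=0$, and $t$ is always strictly increasing along the itinerary from $a$ to $b$.
\item[(b)] An entry $x$ inserted with left neighbour $p$ has $t(x)=L$ if $p=a$, and $t(x)=t(p)+M$ otherwise.
\item[(c)] Every inner entry has $d(N_{a},c(x))\leq t(x)$.
\end{enumerate}
In particular, the number of inner entries stays bounded.
\end{lem}
\begin{proof}
Put $C_{a}=N_{a}$ and $C_{b}=N_{b}$, and put $C_{x}=\{c(x)\}$ for inner entries. Choose the initial values with $t(a)=0$, increasing strictly and so quickly that
\begin{equation}\label{speed}
d(C_{x},C_{y})\leq t(y)-t(x)\quad\text{whenever $x$ is before $y$.}
\end{equation}
Define the later values by (b). It suffices to check that moves preserve (a) and \eqref{speed}, and deletions clearly do.

Let $x$ be inserted between $p$ and $q$, and put $l=t(x)-t(p)\leq M$. Corollary \ref{exact} gives
\begin{equation}\label{step}
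c(x)=\gamma_{l}(C_{p},v(p,q)),\qquad v(p,q)\in C_{q}.
\end{equation}
We have $t(q)-t(p)\geq d(C_{p},C_{q})\geq D(p,q)>M$, so $t(x)<t(q)$. Parts (a) and (d) of Lemma \ref{greedy} give \eqref{speed} for the pairs $(p,x)$ and $(x,q)$. The other pairs involving $x$ follow from the triangle inequality through $c(p)$ or $c(q)$.
\end{proof}

\subsection{Proof of Theorem \ref{stabilizers}}

We show that a segment which is rewritten forever settles onto a single greedy path. Its first inner entry then stabilizes, and this will be the contradiction.

\begin{prop}\label{settle}
Let $(a,b)$ be a segment in which infinitely many insertions occur and no inner entry is permanent. Then $D(a,b)>M$. With $t$ as in Lemma \ref{clock}, from some moment on every inner entry $x$ satisfies
\[
c(x)=\gamma_{t(x)}(N_{a},v(a,b)),\qquad t(x)<D(a,b),\qquad t(x)\in\{L,L+M,L+2M,\ldots\}.
\]
\end{prop}
\begin{proof}
Call $(c(x),t(x))$ the \emph{label} of an inner entry $x$. By Lemma \ref{clock} there are finitely many labels. Call a label \emph{recurrent} if infinitely many entries carry it. Recurrent labels exist, and since every inner entry is eventually deleted, from some moment on all inner entries have recurrent labels. The assertion about the possible values of $t(x)$ then follows from Lemma \ref{clock}(b), by induction on $t(x)$.

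Call a convex set $Z$ \emph{admissible} if it contains $v(p,b)$ for all sufficiently late insertions between an entry $p$ and $b$. We claim that
\begin{equation}\label{claim}
\cW(c,Z)=\cW_{>t}(N_{a},Z)
\end{equation}
for every admissible $Z$ and every recurrent label $(c,t)$.

Let $h$ be a halfspace containing $Z$. We first show that every recurrent label satisfies
\begin{equation}\label{maximum}
d(c,h)\leq\max\{0,\,d(N_{a},h)-t\}.
\end{equation}
If not, choose a counterexample for which the pair $(d(c,h),t)$ is lexicographically largest. Consider a late insertion, between $p$ and $q$, of an entry with this label. By \eqref{step} and Lemma \ref{greedy}(d), one of three cases occurs.
\begin{itemize}
\item $d(c,h)\leq d(v(p,q),h)$. Then $v(p,q)\notin Z$, so $q\neq b$ and $v(p,q)=c(q)$. As $t(q)>t$, the label of $q$ is a larger counterexample.
\item $p\neq a$ and $d(c,h)\leq d(c(p),h)-M$. As $t(p)=t-M$, the label of $p$ is a larger counterexample.
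\item $p=a$ and $d(c,h)\leq d(N_{a},h)-L$. As $t=L$, the label is not a counterexample.
\end{itemize}
This proves \eqref{maximum}. So $c\in h$ if $d(N_{a},h)\leq t$. The converse holds by Lemma \ref{clock}(c). Hence $\hat h$ separates $c$ from $Z$ exactly when $d(N_{a},h)>t$, and this is \eqref{claim}.

The set $N_{b}$ is admissible. Consider a late insertion between an inner entry $p$ and $b$. By Lemma \ref{marked} and \eqref{claim}, we may apply Lemma \ref{tail} to obtain
\begin{equation}\label{end}
D(a,b)=D(p,b)+t(p)+r>t(p)+M,\qquad v(p,b)=v(a,b).
\end{equation}
Let $t^{*}$ be the largest time in a recurrent label. Late entries with time $t^{*}$ are inserted with right neighbour $b$. If the left neighbour is $a$, then $D(a,b)>M\geq L=t^{*}$. If it is an inner entry, then \eqref{end} gives $D(a,b)>t^{*}>M$. In both cases $D(a,b)$ exceeds $M$ and every recurrent time.

Finally, \eqref{end} shows that the single vertex $v(a,b)$ is admissible. For this choice of $Z$, equations \eqref{claim} and \eqref{greedyeq} say that $c=\gamma_{t}(N_{a},v(a,b))$.
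\end{proof}

\begin{proof}[Proof of Theorem \ref{stabilizers}]
By Proposition \ref{unique}, it is enough to derive a contradiction from our infinite sequence of reductions.

The unmarked entries divide the itinerary into finitely many segments. By Lemma \ref{clock} its length stays bounded, so there are finitely many permanent entries. Wait until all of them are present. Consecutive permanent entries then form segments with no permanent inner entries. By Lemma \ref{prefix}, rule (R3) is applied infinitely often at inner entries of one of these segments. Let $(a,b)$ be the leftmost such segment, and wait until (R3) is no longer applied to the left of $a$. From then on $a=x_{m}$ for a fixed $m$. Infinitely many insertions occur in $(a,b)$, so we may also assume that the conclusions of Proposition \ref{settle} hold.

At arbitrarily late moments the right neighbour $x$ of $a$ is an inner entry. It remains the right neighbour until it is deleted. It could be deleted in a collapse only if it were the same coset as $b$, and this is impossible because $d(N_{a},c(x))\leq t(x)<D(a,b)$. So (R3) is applied at the right neighbour of $a$ infinitely often. Call these applications \emph{initial}.

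Consider an initial application at $x$, and let $q$ be the entry after $x$. We claim that
\begin{equation}\label{same}
D(a,q)>M\qquad\text{and}\qquad\sigma(a,q)=\sigma(a,b).
\end{equation}
For $q=b$ this is part of Proposition \ref{settle}. Otherwise $t(q)\geq L+M$, and $d(N_{a},c(q))=t(q)$ by Lemma \ref{greedy}(a). Hence $D(a,q)\geq t(q)-\diam N>M$. A successor is therefore inserted between $a$ and $q$, and Corollary \ref{exact} gives
\[
v(a,q)=c(q)=\gamma_{t(q)}(N_{a},v(a,b)).
\]
The signatures agree by Lemma \ref{greedy}(b), and \eqref{same} is proved.

In particular, an initial application causes no collapse. So (R3) no longer changes the prefix $w_{0}s_{1}\cdots s_{m}w_{m}$. By Lemma \ref{prefix} this prefix is eventually constant, with value $g$ say. After the next initial application, \eqref{same} shows that the right neighbour of $a$ is the coset $F(g,b)$.

Now consider the following initial application, and let $ss'$ be the subword to which it is applied. Then $gsH=F(g,b)$. Applying \eqref{same} to $q=gss'H$ and translating by $g^{-1}$, we find that $D(H,ss'H)>M$ and $F(1,ss'H)=sH$. So the pair $s,s'$ is normal, and (R3) does not apply to it. This contradiction shows that $\mathcal{R}$ terminates, and hence that it is a finite complete rewriting system for $G$.
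\end{proof}

\end{document}
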